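\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\Hr}{\mathsf H}\newcommand{\Er}{\mathsf E}\newcommand{\K}{\mathsf K}
\newcommand{\J}{\mathcal J}\newcommand{\I}{\mathcal I}
\newcommand{\bs}{\beta_{\rm s}}\newcommand{\bgm}{\beta_{\rm gm}}\newcommand{\ep}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title[The phase diagram of the attractive log gas]{The sharp logarithmic HLS inequality on square tori and the phase diagram of the attractive log gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal constant in the zero-defect logarithmic Hardy--Littlewood--Sobolev inequality, or equivalently the Beckner--Onofri inequality, on the square torus of every dimension $d\ne11$. For $d\le10$ the constant is set by concentration at a point. For $d\ge12$ it is set by the lowest Fourier modes. The proof rests on a structure theorem: the mean-field free energy has a minimizer that is a symmetric mixture of products of the densities proportional to $(1+\cos x)^m$. We then obtain the asymptotics of the partition function of the attractive logarithmic gas, including its exact critical behavior for $d\ge12$. This proves all three parts of the phase-diagram conjecture of Delgadino, Gvalani and Rosenzweig.
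\end{abstract}
\maketitle

\section{Introduction}

Give $\T^d=(\R/2\pi\Z)^d$ its normalized Lebesgue measure, and set
\[
\bs=|S^{d-1}|=\frac{2\pi^{d/2}}{\Gamma(d/2)},\qquad g(x)=\frac1{\bs}\sum_{k\in\Z^d\setminus0}|k|^{-d}e^{ik\cdot x}.
\]
The kernel $g$ is smooth away from $0$, and $g+\log|x|$ extends continuously to $0$. The attractive logarithmic gas at inverse temperature $\beta$ has partition function
\[
\K_{N,\beta}=\int_{(\T^d)^N}\exp\Big\{\frac{\beta}{2N}\sum_{i\ne j}g(x_i-x_j)\Big\}\,dx_1\cdots dx_N .
\]
Its mean-field free energy is
\[
\J_\beta=\Hr-\beta\Er,\qquad \Hr(\mu)=\int\mu\log\mu,\qquad \Er(\mu)=\frac1{2\bs}\sum_{k\neq0}|k|^{-d}|\hat\mu(k)|^2,
\]
with $\J_\beta=+\infty$ when $\Hr=+\infty$. Let $\bgm$ be the supremum of the $\beta<2d$ for which the uniform state minimizes $\J_\beta$, that is, for which $\J_\beta\ge0$.

The uniform state can lose minimality in two evident ways. Mass concentrates when $\beta>2d$, and the perturbation $1+\ep\cos x_1$ lowers $\J_\beta$ when $\beta>\bs$. Hence $\bgm\le\min\{2d,\bs\}$, and the minimum equals $2d$ exactly when $d\le10$. The question is whether some distant competitor wins earlier.

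Delgadino, Gvalani and Rosenzweig \cite[\S6.3]{DGR} conjectured that this happens only in dimension eleven, and they predicted the behavior of $\K_{N,\beta}$ in each regime. We prove their conjecture.

\section{Main results and proof strategy}

\subsection{The sharp inequality}

\begin{thm}\label{thm:main}
Let $d\ne11$ and $\beta_*=\min\{2d,\bs\}$. Every probability density $\mu$ on $\T^d$ satisfies
\[
\Hr(\mu)\ge\beta_*\Er(\mu).
\]
Thus $\bgm=2d$ for $d\le10$, and $\bgm=\bs$ for $d\ge12$. If $d\ge12$, the uniform state is the only minimizer of $\J_{\bs}$.
\end{thm}

By the duality identity \eqref{eq:dual} below, this is equivalent to the Beckner--Onofri inequality
\[
\log\int_{\T^d}e^{u}\le\frac{\bs}{2\beta_*}\sum_{k\ne0}|k|^d|\hat u(k)|^2,\qquad \int_{\T^d} u=0 .
\]
The constant is optimal, and there is no additive term.

\subsection{Partition-function asymptotics}

For $\rho\in\R_+^d$, put
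\[
Q(\rho)=\frac{2^d-2}{4(2^d-1)}\sum_j\rho_j^2-\frac{2}{2^{d/2}-1}\sum_{i<j}\rho_i\rho_j .
\]
For $d\ge12$ we have $(d-1)/(2^{d/2}-1)\le11/63$, so $Q>0$ away from the origin. We write $\mu_N=N^{-1}\sum_i\delta_{x_i}$.

\begin{thm}\label{thm:part}
Statements (i) and (ii) hold in every dimension.
\begin{enumerate}
\item[(i)] If $0\le\beta<\bgm$, then
\[
\K_{N,\beta}\longrightarrow\prod_{k\ne0}\big[(1-\beta\hat g(k))e^{\beta\hat g(k)}\big]^{-1/2}.
\]
\item[(ii)] If $0\le\beta<2d$, then $N^{-1}\log\K_{N,\beta}\to-\inf\J_\beta$. The limit is positive exactly when $\beta>\bgm$.
\item[(iii)] Let $d\ge12$. Minimizers of $\J_\beta$ tend to $1$ in entropy as $\beta\downarrow\bs$. At $\beta=\bs$, the free energy reduced to the modes $\pm e_j$ has leading term $Q\big((|\hat\mu(e_j)|^2)_j\big)$. Moreover $\K_{N,\bs}\sim C_dN^{d/2}$, where
\[
C_d=e^{-d}\prod_{|k|>1}\big[(1-|k|^{-d})e^{|k|^{-d}}\big]^{-1/2}\int_{\R_+^d}e^{-Q(\rho)}\,d\rho .
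\]
Under the critical Gibbs measure, $(\sqrt N|\hat\mu_N(e_j)|^2)_{j\le d}$ converges in law to the density proportional to $e^{-Q}$.
\end{enumerate}
\end{thm}

The limit in (i) is the Carleman--Fredholm expression $\det_2(\mathrm{Id}-\beta T_d)^{-1/2}$ of \cite{DGR}. Theorems \ref{thm:main} and \ref{thm:part} together contain every assertion of the conjecture.

\subsection{Relation to previous work}

For $d=1$, Theorem \ref{thm:main} is the Lebedev--Milin inequality. We use it in its dual form \cite{Bec,CL}: every probability density $\nu$ on $\T$ satisfies
\begin{equation}\label{eq:LM}
\Hr(\nu)\ge\sum_{k\ge1}\frac{|\hat\nu(k)|^2}{k}.
\end{equation}
The sharp inequalities on spheres are due to Beckner \cite{Bec} and to Carlen and Loss \cite{CL}, and they rely on conformal invariance. The case $d=2$ of Theorem \ref{thm:main} follows from the uniqueness theorem of Lin and Lucia \cite{LL}. The stability threshold $\bs$ was identified in \cite{CRS}.

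As reported in \cite{DGR}, Lei and Rosenzweig \cite{LR} have obtained the inequality for $2\le d\le6$, and have shown that $\bgm<\bs$ when $d=11$. The exclusion of that dimension is therefore necessary. To our knowledge, the cases $7\le d\le10$ and $d\ge12$ were open.

For the particle system, \cite{DGR} proves the determinant limit for small $\beta$ and a critical lower bound of order $N^{d/2}$. It also announces the full subcritical limit for $2\le d\le6$, and the later preprint \cite{DGR2} concerns sharp partition-function bounds. Theorem \ref{thm:part}(i) may overlap with these works. Part (ii) is of a classical type \cite{CLMP,Kie}. We prove both parts, and no unpublished result is used.

Several of our tools are borrowed. They are the correlation inequalities of \cite{Gin,FKG}, Newman's covariance bound \cite{New}, the concentration estimate of Brezis and Merle \cite{BM}, and the improvement of \eqref{eq:LM} under a rotational symmetry \cite{OPS}. The Laplace analysis follows the pattern of \cite{EN,Bol,BAB}, with the recentering used in \cite{DGR}.

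\subsection{Proof strategy and logical structure}

Some minimizer is a symmetric mixture of products of the densities $\nu_m\propto(1+\cos x)^m$. The reason is that each derivative of the Euler--Lagrange equation in the variables $\cos x_j$ solves a linear equation with a positive kernel, and minimality bounds the norm of that kernel by one.

For such a mixture, H\"older's inequality bounds the energy by a function of a single integer $m$. When $d\le10$, this function lies below the energy of $\nu_m$ on the circle, and \eqref{eq:LM} finishes the proof.

When $d=12$, we keep the two- and three-coordinate correlations. We control the high harmonics by applying \eqref{eq:LM} to the tripled angle, and we control the correlations by the chain rule for entropy. Higher dimensions follow by induction.

The proof uses finitely many numerical evaluations of explicit sums and elementary or Bessel functions. All of them are displayed, rounded in the safe direction.

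\subsection{Organization of the paper}

Section \ref{sec:structure} proves the structure theorem. Sections \ref{sec:low} and \ref{sec:high} prove Theorem \ref{thm:main}, and Section \ref{sec:part} proves Theorem \ref{thm:part}. Section \ref{sec:open} lists what remains open. The appendix records the lattice sums.

\section{The structure of minimizers}\label{sec:structure}

\subsection{Existence and duality}

Let $f_\ep(x)=\log_+(\ep/|x|)$. Then $g-f_\ep$ is continuous.

\begin{lemma}\label{lem:BM}
Let $\nu$ be a measure of mass at most one that gives mass at most $\varrho$ to every ball of radius $\ep$. If $\lambda\varrho\le d/2$ and $2|B_\ep|\le\varrho$, then $\int e^{\lambda f_\ep*\nu}\le2$.
\end{lemma}

\begin{proof}
Jensen's inequality gives $e^{\lambda f_\ep*\nu(x)}\le1+\varrho^{-1}\int_{B_\ep(x)}e^{\lambda\varrho f_\ep(x-y)}d\nu(y)$. Integrate in $x$ and use $\int_{B_\ep}(\ep/|x|)^{d/2}=2|B_\ep|$.
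\end{proof}

For bounded $u$ with mean zero, set $\|u\|^2=\sum|k|^d|\hat u(k)|^2$ and
\[
\mu_u=\frac{e^u}{\int e^u},\qquad \mathcal P_\beta(u)=\log\int e^u-\frac{\bs}{2\beta}\|u\|^2 .
\]

\begin{lemma}\label{lem:exist}
Let $0<\beta<2d$.
\begin{enumerate}
\item[(i)] We have $\beta\Er\le\Hr+C_\beta$ and $\K_{N,\beta}\le e^{C_\beta N}$.
\item[(ii)] The energy $\Er$ is weakly continuous on sublevel sets of $\Hr$. Hence $\J_\beta$ has weakly compact sublevel sets.
\item[(iii)] Minimizers of $\J_\beta$ are smooth. They correspond to the maximizers of $\mathcal P_\beta$ through $u=\beta g*\mu$ and $\mu=\mu_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $C_\beta=\log\int e^{\beta g/2}<\infty$. The entropy inequality and Jensen's inequality give
\[
\beta\Er\le\Hr+\log\int e^{\beta g*\mu/2}\le\Hr+C_\beta.
\]
The integrand of $\K_{N,\beta}$ is $\prod_i(\prod_{j\ne i}e^{\beta g(x_i-x_j)/2})^{1/N}$. H\"older's inequality bounds its integral by $e^{C_\beta(N-1)}$.

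(ii) If $\Hr(\mu)\le C$, then $\ep$-balls have mass $O(1/|\log\ep|)$. For any $\lambda$ and all small $\ep$, Lemma \ref{lem:BM} gives $\lambda\int\mu\,(f_\ep*\mu)\le C+\log2$. So $\Er$ is a uniform limit of continuous functionals on this set. Compactness follows from (i) applied with a slightly larger $\beta$.

(iii) If $\Hr(\mu)<\infty$, then $g*\mu$ is bounded, because $e^{|g|/2}$ is integrable. Expanding the square gives
\begin{equation}\label{eq:dual}
\J_\beta(\mu)+\mathcal P_\beta(u)=\Hr(\mu\,|\,\mu_u)-\frac{\bs}{2\beta}\|u-\beta g*\mu\|^2 .
\end{equation}
The choices $\mu=\mu_u$ and $u=\beta g*\mu$ prove the correspondence. Convolution with $g$ gains $d$ Sobolev derivatives, so the bounded solution of $u=\beta g*\mu_u$ is smooth.
\end{proof}

\subsection{Admissible densities}

For $m\ge0$, let $\nu_m(x)=\binom{2m}{m}^{-1}(2+2\cos x)^m$. Its Fourier coefficients $a_k(m)=a_{-k}(m)$ satisfy
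\begin{equation}\label{eq:ak}
a_k(m)=\frac{\binom{2m}{m+k}}{\binom{2m}{m}}=\prod_{i=1}^k\frac{(m+1-i)_+}{m+i}\le e^{-k^2/(m+1/2)},\qquad k\ge0 .
\end{equation}
The inequality is $\frac{1-z}{1+z}\le e^{-2z}$ with $z=\frac{2i-1}{2m+1}$. We also need
\begin{equation}\label{eq:ident}
\sum_{k\ge1}\frac{a_k(m)}k=\frac12\sum_{j=1}^m\frac1j=:\frac{\eta_m}2,\qquad
\nu_n*\nu_{n'}=\sum_m\frac{\binom nm\binom{n'}m}{\binom{n+n'}n}\,\nu_m .
\end{equation}
The first identity follows from $a_k(m)-a_k(m-1)=k^2a_k(m)/m^2$ and $\sum_{k\ge1}ka_k(m)=m/2$. The second is Vandermonde's identity on the Fourier side.

Write $\xi_j=\cos x_j$. Call a smooth positive probability density $\mu$ on $\T^d$ \emph{admissible} if it has the following three properties.
\begin{itemize}
\item It is invariant under permutations of the coordinates.
\item It is a mixture of products $\nu_{n_1}\otimes\dots\otimes\nu_{n_d}$.
\item Bounded increasing functions of $(\xi_1,\dots,\xi_d)$ have nonnegative covariance under $\mu$.
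\end{itemize}
Marginals of an admissible density are admissible. Its Fourier coefficients are nonnegative and nonincreasing in each $|k_j|$. We write $a_k=\hat\mu(ke_1)$, and we note that $a_1>0$ unless $\mu=1$.

By \eqref{eq:ident}, there is an exchangeable vector $(m_1,\dots,m_d)$ of random integers with $\hat\mu(k)^2=\E\prod_ja_{k_j}(m_j)$. Define
\[
y_m(t)=2\sum_{k\ge1}a_k(m)e^{-tk^2},\qquad \I[f]=\frac1{\Gamma(d/2)}\int_0^\infty t^{d/2-1}f(t)\,dt,\qquad S_d(m)=\I\big[(1+y_m)^d-1\big].
\]
Since $\I[e^{-t|k|^2}]=|k|^{-d}$,
\begin{equation}\label{eq:rep}
2\bs\Er(\mu)=\I\Big[\E\prod_{j}(1+y_{m_j})-1\Big].
\end{equation}

\begin{thm}\label{thm:structure}
Let $0<\beta<2d$. If $\J_\beta$ has a nonuniform minimizer, then it has a nonuniform admissible minimizer.
\end{thm}

\begin{proof}
Let $u\ne0$ maximize $\mathcal P_\beta$.

\step{Step 1: Symmetry.}
Replacing $\hat u$ by $|\hat u|$ preserves $\|u\|$. It does not decrease $\int e^u$, as one sees by expanding the exponential. So we may assume $\hat u\ge0$.

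For such $u$, Ginibre's inequality \cite{Gin} states that $\operatorname{Cov}_{\mu_u}(\cos k\cdot x,\cos l\cdot x)\ge0$ for all $k,l$. Hence $\log\int e^u$ is supermodular in the nonnegative coefficients $\hat u(k)$. Since $\|u\|^2$ is a sum over modes,
\[
\mathcal P_\beta(u\vee u')+\mathcal P_\beta(u\wedge u')\ge\mathcal P_\beta(u)+\mathcal P_\beta(u'),
\]
where $\vee$ and $\wedge$ act on Fourier coefficients. Thus the join of two such maximizers is a maximizer.

Take the join of the images of $u$ under all signed permutations of the coordinates. We obtain a nonzero maximizer, still called $u$, that is symmetric, even in each variable, and has $\hat u\ge0$. Its Chebyshev coefficients decay rapidly, so $u$ is a smooth function of $\xi\in[-1,1]^d$. Put $\mu=\mu_u$.

\step{Step 2: The differentiated equation.}
On $(0,\pi)$, let $A_0$ be $-\partial_x^2$ with Neumann conditions. For $m\ge1$, let
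\[
A_m=-\partial_x^2+\frac{m(m-1)}{\sin^2x}
\]
with Dirichlet conditions. The operator $U_m=\sin^m\!x\,\partial_\xi^m$ annihilates $\cos kx$ for $k<m$. It maps the functions $\cos kx$ with $k\ge m$ to the complete system of Gegenbauer eigenfunctions of $A_m$, with eigenvalues $k^2$. By the Feynman--Kac formula, the kernel of $e^{-tA_m}$ is strictly positive and strictly decreasing in $m$.

For a multi-index $\alpha\ne0$, set
\[
U_\alpha=\bigotimes_jU_{\alpha_j},\qquad G_\alpha=\I\Big[\bigotimes_je^{-tA_{\alpha_j}}\Big],\qquad T_\alpha=\frac\beta\bs\,\mu^{1/2}G_\alpha\,\mu^{1/2}.
\]
The operator $T_\alpha$ is compact and self-adjoint on $L^2((0,\pi)^d)$, and its kernel is positive. By the chain rule, $U_\alpha\mu=\mu(U_\alpha u+R_\alpha)$. Here $R_\alpha$ is $\prod_j\sin^{\alpha_j}x_j$ times a polynomial, with nonnegative coefficients, in the $\xi$-derivatives of $u$ of orders $1,\dots,|\alpha|-1$. Applying $U_\alpha$ to $u=\beta g*\mu$ gives
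\begin{equation}\label{eq:diff}
v_\alpha=T_\alpha(v_\alpha+\mu^{1/2}R_\alpha),\qquad v_\alpha=\mu^{1/2}U_\alpha u .
\end{equation}

\step{Step 3: Positivity.}
The second variation of $\mathcal P_\beta$ gives $\operatorname{Var}_\mu(\phi)\le(\bs/\beta)\|\phi\|^2$. Apply this to $\phi$ odd in $x_j$ and even in the other variables. Such $\phi$ have $\mu$-mean zero, and the inequality becomes $\|T_{e_j}\|\le1$.

Since $R_{e_j}=0$, the function $v_{e_j}$ is zero or is a top eigenfunction of $T_{e_j}$. By the Perron--Frobenius theorem it has constant sign. The sign is nonnegative, because $\int\sin^2\!x_j\,\partial_{\xi_j}u=\hat u(e_j)\ge0$.

If $|\alpha|\ge2$ and $\alpha_j\ge1$, the kernel of $T_\alpha$ is strictly smaller than that of $T_{e_j}$. Testing with a nonnegative top eigenfunction of $T_\alpha$ gives $\|T_\alpha\|<1$. So \eqref{eq:diff} yields $v_\alpha=\sum_{n\ge1}T_\alpha^n\mu^{1/2}R_\alpha$. By induction on $|\alpha|$, every $\partial_\xi^\alpha u$ with $\alpha\ne0$ is nonnegative.

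Consequently all $\xi$-derivatives of $\mu$ are nonnegative. Apply Bernstein's theorem on absolutely monotone functions along segments starting at $(-1,\dots,-1)$. It shows that $\mu$ is a power series in the variables $1+\xi_j$ with nonnegative coefficients, which is the mixture property. Finally $\partial_{\xi_i}\partial_{\xi_j}u\ge0$, so the FKG inequality \cite{FKG} gives the covariance property.
\end{proof}

\section{Dimensions at most ten}\label{sec:low}

\subsection{A theta-function bound}

Let $\Theta(y)=\sum_{k\in\Z}e^{-\pi k^2y}$ and $n=d/2\ge1$. For $0\le\sigma<1$, define
\begin{align*}
\mathcal R_n(\sigma)&=\int_1^\infty\Big[\frac{(1-\sigma y)_+^{n-1}}y+(y-\sigma)^{n-1}\Big]\big(\Theta(y)^{2n}-1\big)\,dy,\\
\Gamma_n(\sigma)&=\int_\sigma^1\frac{(1-x)^n-1}x\,dx+\mathcal R_n(\sigma).
\end{align*}

\begin{lemma}\label{lem:theta}
Let $m\ge1$ and $\sigma=1/(\pi(m+\frac12))$. Then $S_d(m)\le\frac12\bs\big(-\log\sigma+\Gamma_n(\sigma)\big)$. Moreover,
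\begin{align}
\Gamma_n(\sigma)&\le-0.58 &&\text{if } 2\le d\le10 \text{ and } \sigma\le0.128,\label{eq:G5}\\
\Gamma_6(\sigma)&\le0.835-4.5\sigma+9.1\sigma^2 &&\text{if } \sigma\le0.071.\label{eq:G6}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:ak}, $1+y_m(t)\le\Theta(\sigma+t/\pi)$. Therefore
\[
S_d(m)\le\frac{\bs}2\int_\sigma^\infty(y-\sigma)^{n-1}\big(\Theta(y)^{2n}-1\big)\,dy .
\]
On $[\sigma,1]$ use $\Theta(y)^{2n}=y^{-n}+y^{-n}(\Theta(1/y)^{2n}-1)$. Substitute $x=\sigma/y$ in the first term and $y\mapsto1/y$ in the second. This gives the first claim.

Let $M_j=\int_1^\infty y^j(\Theta^d-1)\,dy$. The required values are listed in the appendix. For $n=5,6$ we have $(1-z)_+^{n-1}\le1-(n-1)z+\binom{n-1}2z^2$ for $z\ge0$. Hence
\[
\mathcal R_n(\sigma)\le(M_{-1}+M_{n-1})-(n-1)(M_0+M_{n-2})\sigma+\tbinom{n-1}2(M_1+M_{n-3})\sigma^2 .
\]
On the stated ranges, the first integral in $\Gamma_n$ is at most $-\eta_5+5\sigma-4.5\sigma^2$ for $n=5$, and at most $-\eta_6+6\sigma-7\sigma^2$ for $n=6$. This proves \eqref{eq:G6}. It also gives $\Gamma_5\le-0.6433+0.22\sigma+1.68\sigma^2\le-0.58$.

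For $1\le n\le4$, we have $\Gamma_n(\sigma)\le\int_{0.128}^1\frac{(1-x)^n-1}xdx+\mathcal R_n(0)$. This bound is convex in $n$. It is at most $-0.872+0.11$ at $n=1$, and at most $-1.617+0.88$ at $n=4$. So $\Gamma_n\le-0.73$ on this range.

It remains to treat $n=9/2$. Since $\Theta^{2n}-1=2n\int_0^{\log\Theta}e^{2nv}dv$, the function $\mathcal R_n/n$ is log-convex in $n$. Thus $\mathcal R_{9/2}\le1.007(\mathcal R_4+\mathcal R_5)/2$. The first integral in $\Gamma_n$ is convex in $n$, so
\[
\Gamma_{9/2}\le\tfrac12(-0.73-0.58)+0.007\cdot\tfrac12(0.88+1.64)<-0.58.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} for $d\le10$}

The case $d=1$ is \eqref{eq:LM}, so let $2\le d\le10$. We claim that
\begin{equation}\label{eq:onepar}
S_d(m)\le\tfrac12\bs\,\eta_m\qquad\text{for all }m\ge0 .
\end{equation}
Both sides vanish at $m=0$. For $m=1$ we have $S_d(1)=\sum_{j\ge1}\binom dj j^{-d/2}$, and the claim follows from this table.
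\[
\begin{array}{c|ccccccccc}
d&2&3&4&5&6&7&8&9&10\\\hline
S_d(1)\le&2.5&4.3&6.1&7.6&9.0&10.0&10.9&11.6&12.3\\
\bs/2\ge&3.1&6.2&9.8&13.1&15.5&16.5&16.2&14.8&12.7
\end{array}
\]
For $m\ge2$ we have $\sigma\le0.128$. Use the classical bound $\eta_m\ge\log(m+\frac12)+\gamma_{\rm E}$, where $\gamma_{\rm E}$ is Euler's constant. Since $\gamma_{\rm E}-\log\pi>-0.57$, the claim follows from Lemma \ref{lem:theta}.

Now let $\mu$ be admissible, with one-coordinate marginal $\mu_1$. Apply H\"older's inequality in \eqref{eq:rep}, then \eqref{eq:onepar}, \eqref{eq:ident}, \eqref{eq:LM} and the superadditivity of entropy:
\[
2\Er(\mu)\le\frac{\E S_d(m_1)}{\bs}\le\E\sum_{k\ge1}\frac{a_k(m_1)}k=\sum_{k\ge1}\frac{a_k^2}k\le\Hr(\mu_1)\le\frac{\Hr(\mu)}d .
\]
For $\beta<2d$ and $\mu\ne1$, this gives $\J_\beta(\mu)\ge(2d-\beta)\Er(\mu)>0$. By Theorem \ref{thm:structure}, the only minimizer of $\J_\beta$ is $1$. Let $\beta\uparrow2d$. \qed

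\section{Dimensions twelve and higher}\label{sec:high}

Here $\bs<2d$. By Theorem \ref{thm:structure}, it is enough to prove the following.

\begin{prop}\label{prop:high}
If $d\ge12$ and $\mu\neq1$ is admissible, then $\Hr(\mu)>\bs\Er(\mu)$.
\end{prop}

Until Section \ref{sec:ind} we take $d=12$. Put
\[
r=a_1\in(0,1),\qquad r_2=\E_\mu\xi_1\xi_2,\qquad r_3=\E_\mu\xi_1\xi_2\xi_3,\qquad c_2=0.1724,\qquad c_3=0.2222 .
\]
For a density $\nu$ on the circle, put
\[
\mathsf T(\nu)=0.45\,\hat\nu(3)^2+\sum_{j\ge2}\frac{\hat\nu(3j)^2}j .
\]

\subsection{An upper bound for the energy}

\begin{lemma}\label{lem:energy}
With $\mu_1$ the one-coordinate marginal of $\mu$,
\[
\frac{\bs\Er(\mu)}{12}\le\sum_{k\ge1}\frac{a_k^2}{k^{12}}+\frac{c_2r_2^2+c_3r_3^2+\mathsf T(\mu_1)}{1.0005}.
\]
\end{lemma}

\begin{proof}
\step{Step 1: Reduction to one integer.}
Let $\Xi(y)=\sum_{j\ge3}\binom{12}jy^{j-2}$. Exchangeability and the arithmetic--geometric mean inequality give $\E\,y_{m_1}\cdots y_{m_j}\le\E\,y_{m_1}^{j-2}y_{m_2}y_{m_3}$ for $j\ge3$. So \eqref{eq:rep} gives
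\[
\frac{\bs\Er}{12}\le\sum_{k\ge1}\frac{a_k^2}{k^{12}}+\frac1{24}\,\I\,\E\big[66\,y_{m_1}y_{m_2}+\Xi(y_{m_1})y_{m_2}y_{m_3}\big].
\]

Put $X_m=\frac32a_1(m)$, so that $X_2=1$. By \eqref{eq:ak}, both $y_m/X_m$ and $\Xi(y_m)/X_m$ increase with $m\ge1$. Hence
\[
y_m\le X_my_2+z_m,\qquad \Xi(y_m)\le X_m\Xi(y_2)+z_m',
\]
where $z_m,z_m'$ vanish for $m\le2$ and are defined by equality for $m\ge2$. Both sequences are nonnegative and increasing.

Insert these bounds and expand. Every term that contains $z$ or $z'$ is a product of nonnegative increasing functions of the $m_i$. Its expectation can only grow when all the $m_i$ are replaced by $m_1$, by the layer-cake formula. The two remaining terms have expectations proportional to $r_2^2$ and $r_3^2$. We obtain
\[
\frac{\bs\Er}{12}\le\sum_{k\ge1}\frac{a_k^2}{k^{12}}+C_2r_2^2+C_3r_3^2+\E\,\phi(m_1),
\]
with $C_2=\frac94\cdot\frac{66}{24}\I[y_2^2]$ and $C_3=\frac{27}8\cdot\frac1{24}\I[\Xi(y_2)y_2^2]$. Here $\phi(m)=0$ for $m\le2$, and
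\[
\phi(m)=\tfrac1{24}S_{12}(m)-a_1(m)-C_2a_1(m)^2-C_3a_1(m)^3\qquad(m\ge3).
\]
By the appendix, $0.1722\le C_2\le0.1723$ and $0.2217\le C_3\le0.2220$. In particular $1.0005\,C_i\le c_i$. It remains to show that
\begin{equation}\label{eq:tail}
1.0005\,\phi(m)\le0.45\,a_3(m)+\sum_{j\ge2}\frac{a_{3j}(m)}j\qquad(m\ge3),
\end{equation}
because the right side has expectation $\mathsf T(\mu_1)$ at $m=m_1$.

\step{Step 2: Small $m$.}
We have $S_{12}(3)\le23.05$. For $m\ge4$ and $s=1/(m+\frac12)$, Lemma \ref{lem:theta} gives
\begin{equation}\label{eq:S12}
\tfrac1{24}S_{12}(m)\le0.33382\,(-\log s+1.98-1.43s+0.93s^2).
\end{equation}
These bounds prove \eqref{eq:tail} for $m\le10$:
\[
\begin{array}{c|cccccccc}
m&3&4&5&6&7&8&9&10\\\hline
1.0005\,\phi\le&.021&.049&.073&.097&.121&.144&.165&.186\\
0.45\,a_3\ge&.022&.051&.080&.107&.131&.152&.171&.188
\end{array}
\]

\step{Step 3: Large $m$.}
Let $m\ge11$, so that $s\le2/23$. Since $|1-e^{3ix}|=|1-e^{ix}|\,|1+2\cos x|$, Jensen's inequality gives
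\[
\sum_{j\ge1}\frac{a_{3j}(m)}j=\frac{\eta_m}2-\int\log|1+2\cos x|\,d\nu_m\ge\frac{\eta_m}2-\frac12\log\big(3+4a_1(m)+2a_2(m)\big).
\]
By \eqref{eq:ak}, the last logarithm is at most $\log9-\frac43s+2s^2$, and $a_3(m)\le e^{-9s}$. Also $a_1(m)=\frac{2-s}{2+s}$, which gives
\[
a_1(m)+C_2a_1(m)^2+C_3a_1(m)^3\ge1.3939-2.01s+1.4s^2 .
\]
Combine these with \eqref{eq:S12} and $\eta_m\ge\gamma_{\rm E}-\log s$. The right side of \eqref{eq:tail} exceeds the left side by at least
\[
F(s)=-0.166\log s-0.077-0.867s-0.55e^{-9s}.
\]
On our range, $sF'(s)\le-0.166+4.083se^{-9s}<0$. Finally $F(2/23)>0.001$.
\end{proof}

\subsection{An entropy inequality on the circle}

Let
\[
P(z)=z^2+0.25z^4+0.1z^6+0.06z^8+0.03z^{10}.
\]

\begin{lemma}\label{lem:circle}
If $\nu$ is a mixture of the $\nu_m$ and $z=\hat\nu(1)$, then $\Hr(\nu)\ge P(z)+\mathsf T(\nu)$.
\end{lemma}

\begin{proof}
Let $I_k=I_k(h)$ be the modified Bessel functions, with $0<h\le4$. Put $b_j=I_{3j}/I_0$ and $b=b_1$. The ratio $b$ increases with $h$, and $b\le0.3$.

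\step{Step 1: Tripling the angle.}
Let a bar denote the average over rotations by multiples of $2\pi/3$, and let $p=e^{h\cos x}$. Then $\bar\nu p/\bar p$ is a probability density. Applying \eqref{eq:LM} to the law of $3x$ gives
\[
\Hr(\nu)=\Hr(\bar\nu)+\int\nu\log\frac\nu{\bar\nu}\ge\sum_{j\ge1}\frac{\hat\nu(3j)^2}j+hz-\log I_0-\int\log(1+w)\,d\nu,
\]
where $w=2\sum_{j\ge1}b_j\cos3jx$.

The recurrence $I_{k-1}/I_k=2k/h+I_{k+1}/I_k$ gives $I_{k+1}/I_k\le h/(2k+2)$. It then gives $h^3/b\le(2+\frac{h^2}4)(4+\frac{h^2}6)(6+\frac{h^2}8)\le320$. Hence $b_2\le b\,h^3/960\le b^2/3$ and $\sum_{j\ge2}b_j\le0.34b^2$.

The coefficients of $w$ are nonnegative, and $\hat\nu(k)$ is nonnegative and nonincreasing in $k\geq0$. Therefore
\begin{gather*}
\int w\,d\nu\le2b\,\hat\nu(3)+b^2\hat\nu(6),\qquad \int w^2d\nu\ge2b^2\big(1+\hat\nu(6)\big),\\
\int w^3d\nu\le\int w^3dx+w(0)^3\hat\nu(3)\le2.45b^4+10.8b^3\hat\nu(3).
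\end{gather*}
Since $\log(1+w)\le w-w^2/2+w^3/3$, it follows that
\[
\int\log(1+w)\,d\nu\le-b^2+0.82b^4+(2b+3.6b^3)\hat\nu(3)\le0.55\,\hat\nu(3)^2+\chi(b),
\]
where $\chi(b)=0.82b^2+8b^4$. We have proved
\begin{equation}\label{eq:lines}
\Hr(\nu)-\mathsf T(\nu)\ge hz-\Lambda(h),\qquad \Lambda(h)=\log I_0(h)+\chi(b).
\end{equation}

\step{Step 2: The range $0.7\le z\le1$.}
As $P$ is convex, it suffices to compare it with each line at the two endpoints of an interval.
\[
\begin{array}{c|ccccc}
\text{interval}&[.70,.75]&[.75,.83]&[.83,.92]&[.92,.96]&[.96,1]\\\hline
h&2&2.4&3&3.5&4\\
\Lambda(h)\le&.8318&1.1322&1.6290&2.0789&2.5574
\end{array}
\]
At the six endpoints, $P$ is at most $.5661$, $.6671$, $.8585$, $1.1300$, $1.2755$ and $1.44$. In each case $hz-\Lambda(h)\ge P(z)$.

\step{Step 3: The range $0<z\le0.7$.}
The case $z=0$ gives $\nu=1$ and is trivial. Otherwise take
\[
h=h(z)=2z+z^3+\tfrac56z^5+\tfrac{19}{24}(z^7+z^9).
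\]
Then $h(1-z^2)-z=z-z^3-\frac16z^5-\frac1{24}z^7-\frac{19}{24}z^{11}$. Comparing coefficients gives $h'\cdot(1-z^2-z/h)\le1$.

The ratio $L=I_1/I_0$ solves $L'=1-L^2-L/h$. By comparison, $L(h(z))\le z$. Differentiating in $z$ now shows that $hz-\log I_0(h)\ge\int_0^zh$, and
\[
\int_0^zh-P(z)=z^6R(z),\qquad R(z)=\tfrac7{180}+\big(\tfrac{19}{192}-0.06\big)z^2+\big(\tfrac{19}{240}-0.03\big)z^4 .
\]

The recurrence also gives
\[
\frac1b=\frac{48}{h^3}+\frac8h+\Big(1+\frac8{h^2}\Big)\frac{I_4}{I_3}\ge\frac{48}{h^3}+\frac9h=:\frac1{\bar b}.
\]
We claim that $\bar b/z^3$ increases with $z$. Let $\omega=h/z\in[2,2.83]$, viewed as a function of $z^2$. Then $z^3/\bar b=48/\omega^3+9z^2/\omega$, and this decreases because $\omega'\ge\omega-1\ge\omega^3/16$.

Thus both $\chi(\bar b)/z^6$ and $R$ increase. The following values show that $\chi(\bar b)\le z^6R$ throughout.
\[
\begin{array}{c|cccc}
\text{interval}&[0,.5]&[.5,.62]&[.62,.68]&[.68,.7]\\\hline
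\chi(\bar b)/z^6\text{ at the right end}\le&.0355&.0486&.0605&.0658\\
R\text{ at the left end}\ge&.0388&.0516&.0611&.0674
\end{array}
\]
Now apply \eqref{eq:lines}.
\end{proof}

\subsection{Correlations between coordinates}

\begin{proof}[Proof of Proposition \ref{prop:high} for $d=12$]
\step{Step 1: Reduction.}
By \eqref{eq:LM},
\[
\sum_{k\ge2}\frac{a_k^2}{k^{12}}\le2^{-11}\sum_{k\ge2}\frac{a_k^2}k\le2^{-11}\Big(\frac{\Hr(\mu)}{12}-r^2\Big).
\]
Since $(1-2^{-11})^{-1}<1.0005$, Lemma \ref{lem:energy} reduces the claim to
\begin{equation}\label{eq:goal}
\frac{\Hr(\mu)}{12}>r^2+c_2r_2^2+c_3r_3^2+\mathsf T(\mu_1).
\end{equation}

\step{Step 2: The entropy gained from correlations.}
Let $\gamma=r_2-r^2\ge0$ and $S=\frac{1+r}2-r^2>0$. Since $a_2\le r$, we have $\operatorname{Var}_\mu\xi_1\le S$.

The conditional law of $x_J$ given $x_1,\dots,x_{J-1}$ is a mixture of the $\nu_m$. Call its first Fourier coefficient $z_J$. For $z\ge0$,
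\[
P(z)\ge P(r)+P'(r)(z-r)+\kappa(z-r)^2,\qquad \kappa=1+0.75r^2+0.5r^4+0.42r^6+0.27r^8,
\]
because $z^n-r^n-nr^{n-1}(z-r)\ge(n-1)r^{n-2}(z-r)^2$. The chain rule, Lemma \ref{lem:circle} and the convexity of $\mathsf T$ give
\[
\frac{\Hr(\mu)}{12}\ge P(r)+\mathsf T(\mu_1)+\frac\kappa{12}\sum_{J=2}^{12}\operatorname{Var}z_J .
\]

The covariance of $z_J$ with $\xi_1+\dots+\xi_{J-1}$ is $(J-1)\gamma$. The Cauchy--Schwarz inequality, followed by Jensen's inequality with weights $(J-1)/66$, yields
\[
\frac1{12}\sum_{J=2}^{12}\operatorname{Var}z_J\ge\frac1{12}\sum_{J=2}^{12}\frac{(J-1)\gamma^2}{S+(J-2)\gamma}\ge\frac{5.5\gamma^2}{S+\frac{20}3\gamma}.
\]

\step{Step 3: The energy gained from correlations.}
The function $\xi_1+\xi_2-\xi_1\xi_2$ is increasing, so its covariance with $\xi_3$ is nonnegative. This says that $r_3\le r^3+(2+r)\gamma$. Also $0\le r_3\le r_2\le r$. Hence $e=c_2(r_2^2-r^4)+c_3(r_3^2-r^6)$ satisfies both $e\le\ell\gamma+q\gamma^2$ and $e\le\bar\ell\gamma$, where
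\begin{gather*}
\ell=2c_2r^2+2c_3r^3(2+r),\qquad q=c_2+c_3(2+r)^2,\\
\bar\ell=c_2r(1+r)+c_3r(2+r)(1+r^2).
\end{gather*}
Let $\Delta=P(r)-r^2-c_2r^4-c_3r^6$. By Step 2, \eqref{eq:goal} follows if $\Delta+5.5\kappa\gamma^2/(S+\frac{20}3\gamma)>e$. After clearing the denominator, it suffices to prove
\begin{equation}\label{eq:quad}
\Delta\big(S+\tfrac{20}3\gamma\big)-\ell S\gamma+D\gamma^2>0,\qquad D=5.5\kappa-\tfrac{20}3\bar\ell-qS .
\end{equation}

\step{Step 4: Polynomial inequalities.}
Expanding gives
\[
D\ge4.96-5.09r+2r^2-2.19r^3+1.49r^4+2.31r^6+1.48r^8 .
\]
The right side is convex on $[0,1]$. At $r=0.705$ it exceeds $2.33$, and its slope there is less than $0.02$ in modulus. So $D\ge2.3$.

Next we claim that $\Delta\ge\tau r^4S$, with $\tau=0.095$ for $r\le0.79$ and $\tau=0.115$ for $r\ge0.79$. We have
\[
\Delta/r^4-0.095S=0.0301-0.0475r-0.0272r^2+0.06r^4+0.03r^6 .
\]
This is positive on $[0,0.3]$ by inspection. It is convex on $[0.3,1]$, and at $r=0.64$ it exceeds $0.0006$ with slope less than $0.0002$ in modulus. Similarly,
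\[
\Delta/r^4-0.115S=0.0201-0.0575r-0.0072r^2+0.06r^4+0.03r^6
\]
is positive at $0.79$ and increasing afterwards.

The left side of \eqref{eq:quad} is therefore at least $\tau r^4S^2-(\ell-\frac{20}3\tau r^4)S\gamma+2.3\gamma^2$. This is positive for all $\gamma\ge0$ provided that
\[
\frac{\ell}{r^2}=0.3448+0.8888r+0.4444r^2<\sqrt{9.2\tau}+\tfrac{20}3\tau r^2 .
\]
For $\tau=0.095$, this follows from $0.59-0.8888r+0.1889r^2>0$ on $[0,0.79]$. For $\tau=0.115$, it follows from $0.68-0.8888r+0.32r^2>0$, which holds for all $r$.
\end{proof}

\subsection{Induction on the dimension}\label{sec:ind}

Suppose that Proposition \ref{prop:high} holds in dimension $d\ge12$. Let $\mu\ne1$ be admissible on $\T^{d+1}$, and let $\mu'\ne1$ be its marginal on $\T^d$. Han's inequality gives $\Hr(\mu)\ge\frac{d+1}d\Hr(\mu')$. So it suffices to show that
\begin{equation}\label{eq:ind}
\sum_{k\in\Z^{d+1}\setminus0}\frac{\hat\mu(k)^2}{|k|^{d+1}}\le\frac{d+1}d\sum_{k'\in\Z^d\setminus0}\frac{\hat\mu'(k')^2}{|k'|^{d}} .
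\end{equation}

For $j=1,2$, the modes with $j$ nonzero entries contribute $\frac{d+1}{d+1-j}$ times as much as those among them with $k_{d+1}=0$, by symmetry. For every other mode $k=(k',n)$, use $\hat\mu(k)\le\hat\mu'(k')$. Note that such a $k'$ has at least two nonzero entries.

After this regrouping, the term $|k'|^{-d}\hat\mu'(k')^2$ has coefficient at most $\frac{d+1}d$ when $k'$ has one nonzero entry. For the other $k'$, put $\rho=|k'|\ge\sqrt2$. The coefficient is then at most
\[
\frac2{11\rho}+\frac1\rho\sum_{n\in\Z}\Big(1+\frac{n^2}{\rho^2}\Big)^{-13/2}.
\]
The function $(1+x^2)^{-13/2}$ is a mixture of Gaussians, so Poisson summation shows that this expression decreases in $\rho$. At $\rho=\sqrt2$ it is less than $0.95$. This proves \eqref{eq:ind}, Proposition \ref{prop:high} and Theorem \ref{thm:main}. \qed

\section{Partition-function asymptotics}\label{sec:part}

We write $\E_\mu$ for expectation when $x_1,\dots,x_N$ are independent with density $\mu$. For an even kernel $V$, let $\tilde V(x,y)$ be $V(x-y)$ centered in both variables with respect to $\mu$, and set
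\[
U^\mu_N(V)=\frac1{2N}\sum_{i\ne j}\tilde V(x_i,x_j).
\]

\subsection{Short distances and large deviations}

\begin{lemma}\label{lem:UV}
Let $\lambda\ge1$ and $\varrho=d/(8\lambda)$. Let $\mathcal B$ be the event that $\mu_N$ gives mass at most $\varrho$ to every $\ep$-ball. If $\ep$ is small enough in terms of $\lambda$ and $d$, then
\[
\E_\mu\big[1_{\mathcal B}\,e^{\lambda U_N^\mu(V)}\big]\le C
\]
for all $N$, all densities $\mu\le2$, and all even $V$ with $\|V-f_\ep\|_\infty\le\ep$. The constant $C$ is universal.
\end{lemma}

\begin{proof}
Let $I$ be a uniformly random subset of $\{1,\dots,N\}$. Then $U_N^\mu(V)$ is the average over $I$ of $2\sum_{i\in I}\varphi(x_i)$, where $\varphi=N^{-1}\sum_{j\notin I}\tilde V(\cdot,x_j)$. By Jensen's inequality we may fix $I$.

On $\mathcal B$, the measure $\nu=N^{-1}\sum_{j\notin I}\delta_{x_j}$ also gives mass at most $\varrho$ to $\ep$-balls. We keep only this condition. For small $\ep$ we have $|\varphi|\le f_\ep*\nu+1$, so Lemma \ref{lem:BM} gives $\int e^{4\lambda|\varphi|}d\mu\le4e^{4\lambda}$. Since $\int\varphi\,d\mu=0$,
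\[
\int e^{2\lambda\varphi}d\mu\le1+2\lambda^2\int\varphi^2e^{2\lambda|\varphi|}d\mu\le1+C_\lambda\|\varphi\|_{L^4(\mu)}^2 .
\]
Integrating out $(x_i)_{i\in I}$ leaves at most $\E_\mu\exp(C_\lambda N\|\varphi\|^2_{L^4(\mu)})$.

Let $\delta=\sup_y\|\tilde V(\cdot,y)\|_{L^4(\mu)}$, which tends to zero uniformly as $\ep\to0$. The variable $Y=\sqrt N\|\varphi\|_{L^4(\mu)}/\delta$ has $\E Y^4\le3$. It changes by at most $2/\sqrt N$ when one point moves. By the bounded-differences inequality, $\E e^{cY^2}\le C$ with universal constants. Choose $\ep$ so that $C_\lambda\delta^2\le c$.
\end{proof}

\begin{lemma}\label{lem:LD}
If $0<\beta<2d$ and $\mathcal C$ is a weakly closed set of probability measures, then
\[
\limsup_{N\to\infty}\frac1N\log\E_1\Big[1_{\{\mu_N\in\mathcal C\}}e^{\frac\beta{2N}\sum_{i\ne j}g(x_i-x_j)}\Big]\le-\inf_{\mathcal C}\J_\beta .
\]
\end{lemma}

\begin{proof}
Fix $p>1$ with $p\beta<2d$, and take $\mathcal B$ as in Lemma \ref{lem:UV} with $\lambda=\beta p/(p-1)$. We may assume $\lambda\ge1$.

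A covering argument gives $\mathbb P(\mathcal B^c)\le C_\ep2^N(C\ep^d)^{\varrho N}$. By H\"older's inequality and Lemma \ref{lem:exist}(i), the contribution of $\mathcal B^c$ has an exponential rate that tends to $-\infty$ as $\ep\to0$.

On $\mathcal B$, write $g=(g-f_\ep)+f_\ep$ and apply H\"older's inequality with exponents $p$ and $p/(p-1)$. By Lemma \ref{lem:UV}, the second factor has rate $O(\|f_\ep\|_1)$. The kernel $g-f_\ep\le g$ is continuous. By the theorems of Sanov and Varadhan, the first factor has rate at most $-p^{-1}\inf_{\mathcal C}\J_{p\beta}$.

Let $\ep\to0$ and then $p\downarrow1$. The last limit is justified because $\Er\le C(1+\J_{p\beta})$ uniformly for $p$ near $1$, by Lemma \ref{lem:exist}(i).
\end{proof}

\subsection{Laplace asymptotics near the uniform state}

\begin{prop}\label{prop:local}
Let $\beta>0$, and let $W-\beta g$ be an even real trigonometric polynomial. Assume that $\hat W(0)=0$ and $\sup_k\hat W(k)<1$. There are $\delta>0$ and $p>1$ such that, for every sufficiently small weak neighborhood $\mathcal A$ of $1$,
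\[
\sup_N\ \sup_{\|\mu-1\|_\infty\le\delta}\E_\mu\big[1_{\{\mu_N\in\mathcal A\}}e^{pU_N^\mu(W)}\big]<\infty .
\]
If $\mu$ depends on $N$ and tends to $1$ uniformly, then
\[
\E_\mu\big[1_{\{\mu_N\in\mathcal A\}}e^{U_N^\mu(W)}\big]\longrightarrow\mathsf D(W):=\prod_{k\ne0}\big[(1-\hat W(k))e^{\hat W(k)}\big]^{-1/2}.
\]
\end{prop}

\begin{proof}
Choose $p>1$ and $a\in(0,1)$ with $p^2\sup\hat W<a$, and with $\lambda=\beta p^2/(p-1)\ge1$. Since $W-\beta f_\ep$ is continuous, we can write $W=W_0+\beta V$, where $W_0$ is an even trigonometric polynomial and $\|V-f_\ep\|_\infty\le\ep$. For small $\ep$, Lemma \ref{lem:UV} applies and $p^2\sup\hat W_0\le a$. Moreover $\{\mu_N\in\mathcal A\}\subset\mathcal B$ when $\mathcal A$ is small. By H\"older's inequality, it remains to bound the expectation of $1_{\{\mu_N\in\mathcal A\}}e^{p^2U_N^\mu(W_0)}$.

Let $M\in\R^n$ be the vector of $\mu$-centered empirical means of the nonconstant real orthonormal modes of $W_0$. Then $p^2U_N^\mu(W_0)\le aN|M|^2/2+C$. Choose $a'\in(1,1/a)$. If $\delta_1$ and $\delta$ are small, then
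\[
\E_\mu e^{N\zeta\cdot M}\le e^{a'N|\zeta|^2/2}\qquad\text{for }|\zeta|\le2\delta_1 .
\]
Shrinking $\mathcal A$ and $\delta$, we may assume $|M|\le\delta_1$ on $\mathcal A$. There,
\[
e^{aN|M|^2/2}\le CN^{n/2}\int_{|\zeta|\le2\delta_1}e^{N\zeta\cdot M-N|\zeta|^2/(2a)}\,d\zeta .
\]
Taking expectations proves the uniform bound.

For the limit, note that $\E_\mu U_N^\mu(V')^2\le C\|V'\|_2^2$ for every even kernel $V'$. Fourier truncation and the multivariate central limit theorem show that $U_N^\mu(W)$ converges in law to $\frac12\sum_{k\ne0}\hat W(k)(Z_k^2-1)$, with independent standard Gaussians $Z_k$. Also $\mathbb P(\mu_N\in\mathcal A)\to1$. The uniform bound provides uniform integrability, and the Gaussian expectation is $\mathsf D(W)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:part}}

\step{Parts (i) and (ii).}
The case $\beta=0$ is trivial. If $0<\beta<\bgm$, then $1$ is the only minimizer of $\J_\beta$, and $\beta\hat g<1$. By Lemmas \ref{lem:exist}(ii) and \ref{lem:LD}, the event $\{\mu_N\notin\mathcal A\}$ contributes $O(e^{-cN})$ for every open neighborhood $\mathcal A$ of $1$. Proposition \ref{prop:local}, with $W=\beta g$ and $\mu=1$, gives (i).

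In (ii), the upper bound is Lemma \ref{lem:LD}. The lower bound follows from Jensen's inequality, which gives $\log\K_{N,\beta}\ge(N-1)\beta\Er(\mu)-N\Hr(\mu)$ for every $\mu$ of finite entropy. The statement about positivity is the definition of $\bgm$.

\step{Part (iii): Continuity.}
As $\beta\downarrow\bs$, minimizers have bounded entropy by Lemma \ref{lem:exist}(i). Their limit points minimize $\J_{\bs}$, so they equal $1$ by Theorem \ref{thm:main}. Hence $\Hr\le\beta\Er\to0$ along minimizers.

\step{Part (iii): The reduced free energy.}
Let $\Psi=(\sqrt2\cos x_j,\sqrt2\sin x_j)_{j\le d}$, and write
\[
\bs g(x-y)=\Psi(x)\cdot\Psi(y)+W(x-y).
\]
Then $\hat W(k)=|k|^{-d}1_{|k|>1}\le2^{-d/2}$. For small $\zeta\in\R^{2d}$, the implicit function theorem gives a density
\[
\mu_\zeta=Z_\zeta^{-1}e^{\zeta\cdot\Psi+h_\zeta},\qquad h_\zeta=W*\mu_\zeta,
\]
which depends smoothly on $\zeta$, with $\mu_0=1$. Put $\Pi(\zeta)=\log Z_\zeta-\frac12\int h_\zeta\mu_\zeta$.

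The number $\Pi(\zeta)$ is the critical value of $\log\int e^{u_1+h}-\frac12\|h\|^2$, where $u_1=\zeta\cdot\Psi$ and $h$ ranges over the modes $|k|>1$. Let $\rho_j=|\hat u_1(e_j)|^2$, so that $\sum\rho_j=|\zeta|^2/2$. Expanding, and using that $\Pi$ is even,
\[
\Pi(\zeta)=\sum_j\Big(\rho_j-\frac{\rho_j^2}4\Big)+\frac18\sum_{|k|>1}\frac{|\widehat{u_1^2}(k)|^2}{|k|^d-1}+O(|\zeta|^6)=\frac{|\zeta|^2}2-Q(\rho)+O(|\zeta|^6).
\]
Here we used that $|\widehat{u_1^2}|^2$ equals $\rho_j^2$ at $\pm2e_j$, and equals $4\rho_i\rho_j$ at $\pm e_i\pm e_j$.

The density $\mu_\zeta$ solves the Euler--Lagrange equation in the modes $|k|>1$. So the reduced free energy at $M=\int\Psi\mu_\zeta=\nabla\Pi(\zeta)$ is $\zeta\cdot M-\Pi(\zeta)-|M|^2/2$. Since $M=\zeta+O(|\zeta|^3)$, its leading term is $Q$.

\step{Part (iii): The critical partition function.}
By Theorem \ref{thm:main} and Lemma \ref{lem:LD}, we may restrict to $\mu_N\in\mathcal A$ with error $O(e^{-cN})$. Let $M_N=\int\Psi\,d\mu_N$. Since $|\Psi|^2=2d$,
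\[
\exp\Big\{\frac1{2N}\sum_{i\ne j}\Psi(x_i)\cdot\Psi(x_j)\Big\}=e^{-d}\Big(\frac N{2\pi}\Big)^d\int_{\R^{2d}}e^{N\zeta\cdot M_N-N|\zeta|^2/2}\,d\zeta .
\]
Fix a small $\delta_2>0$, and shrink $\mathcal A$ so that $|M_N|\le\delta_2/2$ on it. Restricting the integral to $|\zeta|\le\delta_2$ then causes an exponentially small relative error. Centering $W$ at $\mu_\zeta$ gives the exact identity
\[
N\zeta\cdot M_N+\frac1{2N}\sum_{i\ne j}W(x_i-x_j)=\sum_i\log\mu_\zeta(x_i)+N\Pi(\zeta)+U_N^{\mu_\zeta}(W)-\int h_\zeta\,d\big(\mu_N-\tfrac12\mu_\zeta\big).
\]
The last term is $O(|\zeta|)$. Therefore, up to exponentially small errors,
\[
\K_{N,\bs}=e^{-d}\Big(\frac N{2\pi}\Big)^d\int_{|\zeta|\le\delta_2}e^{-N(|\zeta|^2/2-\Pi(\zeta))}\,\E_{\mu_\zeta}\Big[1_{\{\mu_N\in\mathcal A\}}e^{U_N^{\mu_\zeta}(W)+O(|\zeta|)}\Big]d\zeta .
\]

Substitute $\zeta=N^{-1/4}\zeta'$. By Proposition \ref{prop:local}, the expectation is bounded, and it tends to $\mathsf D(W)$ for each fixed $\zeta'$. Also $|\zeta|^2/2-\Pi(\zeta)\ge c|\zeta|^4$ for small $\delta_2$. Dominated convergence and polar coordinates in each of the $d$ planes give
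\[
N^{-d/2}\K_{N,\bs}\longrightarrow e^{-d}\,\mathsf D(W)\int_{\R_+^d}e^{-Q}=C_d .
\]

Inserting a bounded continuous function of $\zeta'$ shows that $N^{1/4}\zeta$ converges in law to the density proportional to $e^{-Q}$. Given the particles, $\zeta$ is Gaussian with mean $M_N$ and covariance $N^{-1}\mathrm{Id}$. So $N^{1/4}M_N$ has the same limit, which is the last assertion. \qed

\section{Consequences and open problems}\label{sec:open}

Together with the result of Lei and Rosenzweig \cite{LR} quoted above, Theorem \ref{thm:main} shows that eleven is the only dimension in which the uniform phase loses minimality strictly before both collapse and linear instability.

We do not determine the value of $\bgm$ for $d=11$, nor the behavior of $\K_{N,\beta}$ at that point. The conjecture of \cite{DGR} asserts nothing about either. Theorem \ref{thm:structure} holds in that dimension, and it reduces the search for the competing phase to admissible densities.

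Above $\bgm$, uniqueness of the minimizer up to translation remains open, as does the constant-order correction to Theorem \ref{thm:part}(ii). The same is true of the optimal constant on rectangular tori, where the permutation symmetry used here is absent.

\appendix
\section{Lattice sums}

Write $\Theta(y)^d-1=\sum_{j\ge1}N_d(j)e^{-\pi jy}$, where $N_d(j)$ counts the representations of $j$ as a sum of $d$ squares. The sequences begin as follows.
\[
\begin{array}{c|l}
d&N_d(1),\,N_d(2),\,\dots\\\hline
2&4,\ 4,\ 0,\ 4,\ 8\\
8&16,\ 112,\ 448,\ 1136,\ 2016\\
10&20,\ 180,\ 960,\ 3380,\ 8424,\ 16320\\
12&24,\ 264,\ 1760,\ 7944,\ 25872,\ 64416
\end{array}
\]
Integrate term by term. The bound $N_d(j)\le\Theta(\frac12)^de^{\pi j/2}\le68\,e^{\pi j/2}$ shows that eight terms give each moment to within $10^{-4}$. One finds
\[
\begin{array}{c|lll}
d=2&M_{-1}+M_0\le0.11\\
d=8&M_{-1}+M_3\le0.88\\
d=10&M_{-1}+M_4\le1.64,&M_0+M_3\ge1.195,&M_1+M_2\le1.03\\
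d=12&M_{-1}+M_5\le3.285,&M_0+M_4\ge2.1,&M_1+M_3\le1.61 .
\end{array}
\]

For $d=12$, the functional $\I$ sends $e^{-jt}$ to $j^{-6}$. We have
\[
y_2=\tfrac43e^{-t}+\tfrac13e^{-4t},\qquad y_3=\tfrac32e^{-t}+\tfrac35e^{-4t}+\tfrac1{10}e^{-9t}.
\]
So the quantities used in Lemma \ref{lem:energy} are finite sums:
\[
\I[y_2]=\tfrac43+\tfrac1{12288},\qquad \I[y_2^2]=0.027835\ldots,\qquad 19.415\le S_{12}(2)\le19.416,\qquad S_{12}(3)\le23.05 .
\]
The bounds on $C_2$ and $C_3$ follow from $\I[\Xi(y_2)y_2^2]=S_{12}(2)-12\,\I[y_2]-66\,\I[y_2^2]$.

\begin{thebibliography}{CLMP}
\bibitem[BAB]{BAB} G. Ben Arous and M. Brunaud, \emph{M\'ethode de Laplace: \'etude variationnelle des fluctuations de diffusions de type ``champ moyen''}, Stochastics Stochastics Rep. 31 (1990).
\bibitem[Bec]{Bec} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. 138 (1993).
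\bibitem[Bol]{Bol} E. Bolthausen, \emph{Laplace approximations for sums of independent random vectors II}, Probab. Theory Related Fields 76 (1987).
\bibitem[BM]{BM} H. Brezis and F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991).
\bibitem[CLMP]{CLMP} E. Caglioti, P.-L. Lions, C. Marchioro and M. Pulvirenti, \emph{A special class of stationary flows for two-dimensional Euler equations: a statistical mechanics description}, Comm. Math. Phys. 143 (1992).
\bibitem[CL]{CL} E. Carlen and M. Loss, \emph{Competing symmetries, the logarithmic HLS inequality and Onofri's inequality on $S^n$}, Geom. Funct. Anal. 2 (1992).
\bibitem[CRS]{CRS} A. Chodron de Courcel, M. Rosenzweig and S. Serfaty, \emph{The attractive log gas: stability, uniqueness, and propagation of chaos}, Commun. Amer. Math. Soc. 5 (2025).
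\bibitem[DGR]{DGR} M. G. Delgadino, R. Gvalani and M. Rosenzweig, \emph{Sharp mean-field estimates for diffusive log/Riesz gases in the Hilbert--Schmidt regime}, arXiv:2609.02743.
\bibitem[DGR2]{DGR2} M. G. Delgadino, R. Gvalani and M. Rosenzweig, \emph{Sharp partition function bound for the attractive logarithmic gas}, arXiv:2611.14914.
\bibitem[EN]{EN} R. S. Ellis and C. M. Newman, \emph{Limit theorems for sums of dependent random variables occurring in statistical mechanics}, Z. Wahrsch. Verw. Gebiete 44 (1978).
\bibitem[FKG]{FKG} C. M. Fortuin, P. W. Kasteleyn and J. Ginibre, \emph{Correlation inequalities on some partially ordered sets}, Comm. Math. Phys. 22 (1971).
\bibitem[Gin]{Gin} J. Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm. Math. Phys. 16 (1970).
\bibitem[Kie]{Kie} M. K.-H. Kiessling, \emph{Statistical mechanics of classical particles with logarithmic interactions}, Comm. Pure Appl. Math. 46 (1993).
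\bibitem[LR]{LR} Y. Lei and M. Rosenzweig, work in preparation, as cited in \cite{DGR}.
\bibitem[LL]{LL} C.-S. Lin and M. Lucia, \emph{Uniqueness of solutions for a mean field equation on torus}, J. Differential Equations 229 (2006).
\bibitem[New]{New} C. M. Newman, \emph{Normal fluctuations and the FKG inequalities}, Comm. Math. Phys. 74 (1980).
\bibitem[OPS]{OPS} B. Osgood, R. Phillips and P. Sarnak, \emph{Extremals of determinants of Laplacians}, J. Funct. Anal. 80 (1988).
\end{thebibliography}

\end{document}
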